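\documentclass[12pt]{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{enumerate}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\ans}[1]{\langle #1 \rangle}
\newcommand{\stack}{\mathbin{\triangleright}}
\newcommand{\comb}{\operatorname{comb}}
\newcommand{\SINK}{\mathrm{SINK}}
\newcommand{\UNI}{\mathrm{UNIMODAL}}

\title{A Superpolynomial Quantum Query Lower Bound for Finding the Sink of an Acyclic Unique Sink Orientation}
\author{Claude}
\date{Autonomous unpublished manuscript}

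\begin{document}
\maketitle

\begin{abstract}
An orientation of the $n$-cube is a unique sink orientation if every face has exactly one sink. Like Tarski fixed points, acyclic unique sink orientations give a black-box model for solving stochastic games. We show that every quantum algorithm, and hence every randomized algorithm, needs $n^{(1/8-o(1))\log n}$ queries to find the sink. This holds even if each query also returns the value of a completely unimodal function inducing the orientation. The best published lower bound was $\Omega(n^2/\log n)$, and it applied only to deterministic algorithms. The proof has two ingredients. The first is a class of completely unimodal functions that can be rebuilt around any new sink while keeping most of their answers. The second is a composition theorem that uses this freedom to hide a hard instance inside another one of nearly the same dimension.
\end{abstract}

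\section{Introduction}

There are two standard ways to solve a turn-based stochastic game, and each has a standard black-box abstraction. Value iteration looks for a fixed point of a monotone map. Its abstraction is the Tarski fixed point problem \cite{EPRY20}. Strategy improvement looks for a strategy of one player that no single switch improves. If that player has $n$ binary choices, the strategies are the vertices of the $n$-cube. Directing each edge toward the better strategy, with ties suitably broken, gives an acyclic orientation in which every face has exactly one sink \cite{Lud95,BV05}. The abstraction of strategy improvement is to find the sink of such an \emph{acyclic unique sink orientation}. This too is a fixed point problem, for the map that flips all outgoing coordinates of a vertex.

Much is now known about the first abstraction. Phillips \cite{Phi26} determined its quantum query complexity in two dimensions. Later work showed that in high dimension it needs superpolynomially many queries, both for randomized algorithms \cite{CGLRY26} and for quantum algorithms \cite{LMYZ26}. Much less is known about the second. The best published upper bound is $e^{\sqrt{(2+o(1))n}}$ expected queries \cite{HZ26}. The best published lower bound is the $\Omega(n^2/\log n)$ bound of Schurr and Szab\'o \cite{SS04} for deterministic algorithms, and no better one has been published for orientations with cycles. Whether polynomially many queries suffice is a long-standing open problem \cite{SW01,Zwi26}.

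We show that they do not, even for quantum algorithms. As in \cite{Phi26}, the proof rests on a composition theorem. The compositions used for Tarski fixed points gain their hardness from ordered search along a long coordinate, and the cube has no long coordinates. Ours instead makes the algorithm solve many independent instances in succession on almost the same set of coordinates. Each instance is invisible while the algorithm works on the preceding ones.

\subsection{Model}

A \emph{face} of the cube $\{0,1\}^n$ is obtained by fixing some of the coordinates. An orientation of the edges of the cube is a \emph{unique sink orientation} (USO) if every face contains exactly one vertex with no outgoing edge inside that face. An acyclic USO is called an AUSO. The \emph{outmap} of an orientation sends each vertex to the set of coordinates of its outgoing edges.

\begin{definition}[$\SINK(n)$]
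The input is an oracle for the outmap of an AUSO of $\{0,1\}^n$. The task is to output the sink.
\end{definition}

A function $v:\{0,1\}^n\to\mathbb{R}$ is \emph{completely unimodal} if adjacent vertices have different values and every face has exactly one local minimum. Directing each edge toward its smaller endpoint then gives an AUSO. Our lower bound also holds for the following problem, whose oracle is stronger.

\begin{definition}[$\UNI(n)$]
The input is a completely unimodal function $v$ on $\{0,1\}^n$. A query at $x$ returns both $v(x)$ and the outmap at $x$. The task is to output the minimizer of $v$.
\end{definition}

The quantum query complexity of either problem is the least number of queries with which a quantum algorithm solves every input with probability at least $2/3$. Computation between queries is free. Section~\ref{sec:prelim} gives the details. All logarithms are in base $2$.

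\subsection{Our contributions}

We prove the following lower bound.

\begin{theorem}\label{thm:main}
The quantum query complexities of $\SINK(n)$ and $\UNI(n)$ are at least $n^{(1/8-o(1))\log n}$.
\end{theorem}

Classical algorithms are special quantum algorithms, and AUSOs are special USOs, so we also get the following.

\begin{corollary}
Deterministic and bounded-error randomized algorithms need $n^{(1/8-o(1))\log n}$ queries for $\SINK(n)$ and $\UNI(n)$. In all three models, the same bound holds for finding the sink of a general USO.
\end{corollary}

Theorem~\ref{thm:main} comes from a single distribution on which an algorithm with few queries makes essentially no progress.

\begin{theorem}\label{thm:dist}
Let $n\ge 2$ and $L\ge 1$ be integers, and put
\[
\delta=4^{-L-2},\qquad r=\left\lfloor \frac{\delta n}{\log^4 n}\right\rfloor,\qquad \epsilon=2^{-(\log^3 n)/4}.
\]
Suppose $r\ge 1$. There is a distribution on inputs to $\UNI(n)$, with uniformly distributed minimizer $c$, such that every quantum algorithm making fewer than $r^L$ queries satisfies the following.
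\begin{enumerate}[(a)]
\item It outputs a vertex with fewer than $\delta n/2$ outgoing edges with probability at most $\epsilon^2$.
\item The joint distribution of $c$ and its output is within total variation distance $\epsilon$ of one in which the two are independent.
\end{enumerate}
\end{theorem}

By part (b), even predicting one coordinate of the sink is hard. Part (a) shows that it is hard to be approximately locally optimal.

\begin{corollary}\label{cor:approx}
For $n^{-1/2}\le\eta\le 1/128$, finding a vertex of an AUSO with fewer than $\eta n$ outgoing edges requires $n^{\Omega(\log(1/\eta))}$ quantum queries.
\end{corollary}

The engine of the proof is a composition theorem for families of input distributions, which we call \emph{ensembles}. Informally, an ensemble is $(\delta,B,M,\alpha)$-hard if, in every dimension $d\le n$, an algorithm with fewer than $M$ queries can only find vertices that have at least $\delta d-B$ outgoing edges, except with probability $\alpha^2$. Definition~\ref{def:hard} is the formal version.

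\begin{theorem}\label{thm:composition}
Fix integers $n,b\ge1$ and put $\beta=\sqrt{n2^{-b}}$. Let $0<\delta\le 1/4$ and $0<B_1\le B_2$. Suppose there are a $(4\delta,B_1,M_1,\alpha_1)$-hard ensemble and a $(\delta,B_2,M_2,\alpha_2)$-hard ensemble. Then there is an ensemble that is
\[
\bigl(\delta,\; B_2+b+1,\; M_1+M_2,\; \alpha_2+2M_1(\alpha_1+\beta)\bigr)\text{-hard}.
\]
\end{theorem}

The query counts add, but the two ensembles pay different prices. The first loses a factor of $4$ in its number of outgoing edges. The second loses only an additive $b+1$, which will be polylogarithmic. We can therefore chain polynomially many copies of an ensemble for a single factor of $4$, and we can afford $\Omega(\log n)$ such factors.

\section{Related Work}

The query complexity of Tarski fixed points on the grid $[N]^k$ was shown to be $\Omega(\log^2N)$ for $k=2$ in \cite{EPRY20}. Phillips \cite{Phi26} extended this to quantum algorithms through a composition theorem for the spectral adversary method. The papers \cite{LW26,CGLRY26,LMYZ26} show how to gain a logarithmic factor at the price of multiplying the dimension by a constant, and \cite{CGLRY26} gives an upper bound of $O(5^k(\log N)^{\lceil\log k\rceil})$. Our recursion has the same overall shape as these lower bounds, though the mechanism is different. A similar shape appears in the diameter bound of Kalai and Kleitman \cite{KK92}. In contrast to both problems, fixed points of $\ell_\infty$-contractions, which also capture stochastic games, can be approximated with polynomially many queries \cite{CLY24}.

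USOs first arose from linear complementarity problems \cite{StW78}, and they also capture linear programming \cite{GS06}. Szab\'o and Welzl \cite{SW01} initiated the study of their query complexity and gave exponential-time algorithms. Completely unimodal functions were studied in \cite{HSLW88,Hok88}. For AUSOs, the randomized method of \cite{Kal92,MSW96} takes $e^{O(\sqrt n)}$ queries \cite{Gar02}, and the constant in the exponent was recently improved in \cite{HZ26}.

Superpolynomial lower bounds on AUSOs are known for particular pivot rules, including Random-Facet \cite{Mat94} and Random-Edge \cite{MS06}. Exponential lower bounds against all randomized and quantum algorithms are known for local search on the cube \cite{Ald83,Aar06}. Those instances are not completely unimodal. They hide a long path, whereas in an AUSO every vertex reaches the sink along a directed path of length at most $n$.

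The closest earlier work is that of Schurr and Szab\'o \cite{SS04}. Their adaptive adversary answers almost $n$ queries, finds an untouched face of logarithmic codimension into which all edges can be made to point, and restarts inside it. The idea of restarting in such a face is theirs, and our combing and stacking operations are variants of their product and reorientation constructions. What is new here is that the face is hidden in a distribution fixed in advance, and that the result can be modified again, so that the coordinates spent on earlier restarts are recovered. Our quantum analysis uses the hybrid method of \cite{BBBV97}.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Notation.} For a finite set $I$, let $Q_I=\{0,1\}^I$. We write $x^i$ for the vertex $x$ with coordinate $i$ flipped, and $x\sd y$ for the set of coordinates on which $x$ and $y$ differ. For $v:Q_I\to\mathbb{R}$, the \emph{outmap} and the \emph{answer} at $x$ are
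\[
s_v(x)=\{i\in I\mid v(x^i)<v(x)\},\qquad v\ans{x}=(v(x),s_v(x)).
\]
An \emph{upset} on $I$ is a possibly empty family $\cF\subseteq 2^I$ that is closed under taking supersets. For a \emph{center} $c\in Q_I$ and an upset $\cF$, define the \emph{region}
\[
R(c,\cF)=\{x\in Q_I\mid x\sd c\in\cF\}.
\]
Moving away from $c$ never leaves this region.

\paragraph{Quantum query model.} An oracle is a map $O$ from a finite set of addresses to a set of answers. An algorithm acts on an address register and a workspace. It alternates input-independent unitaries with queries and then measures its output. We allow a query to be any operator
\[
\sum_z |z\rangle\langle z|\otimes G_{z,O(z)},
\]
where the workspace unitaries $G_{z,a}$ are chosen by the algorithm and may depend on the step. The usual query, which adds $O(z)$ into a register, is a special case, so our lower bounds apply to it.

The general form has a convenient closure property. Suppose $O'(z)=g(z,O(\phi(z)))$ for known maps $g$ and $\phi$. Then one query to $O'$ can be simulated by one query to $O$: keep $z$ in the workspace, compute the address $\phi(z)$, absorb $g$ into the unitaries $G$, and uncompute the address.

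\paragraph{Hybrid method.} We use the argument of \cite{BBBV97} in the following form.

\begin{lemma}\label{lem:hybrid}
Run a $T$-query algorithm twice. Query $t$ is answered by $O_t$ in the first run and by $O'_t$ in the second. Let $p_t$ be the probability that, just before query $t$ of the first run, measuring the address register gives an address where $O_t$ and $O'_t$ differ. Then the two final states are at distance at most $2\sum_{t}\sqrt{p_t}$.
\end{lemma}

\begin{proof}
Switch the queries from $O_t$ to $O'_t$ one at a time, starting with the last. When query $t$ is switched, the state before it is that of the first run. The two query operators are unitary and agree outside a component of norm $\sqrt{p_t}$, so the final state moves by at most $2\sqrt{p_t}$.
\end{proof}

\section{Proof of the Lower Bound}

Suppose an algorithm has only seen vertices with many outgoing edges. Each such vertex has many edges pointing toward a uniformly random vertex $c$. We would like to conclude that, for all the algorithm knows, the function could be lowest on a large face through $c$, and that this face could hold a fresh instance. For this we must change the function at the vertices the algorithm has not seen without losing complete unimodality. We must also be able to do the same to the result.

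Section~\ref{sec:flexible} builds a class of functions that allows both. Section~\ref{sec:composition} proves the composition theorem, and Section~\ref{sec:iterate} iterates it. Proofs that are only sketched or omitted in these sections are given in full in Appendices~\ref{app:flexible}, \ref{app:composition} and~\ref{app:iterate}, respectively.

\subsection{Flexible Functions}\label{sec:flexible}

We construct functions from their largest values downward, so we need a notion of a function that has been specified on only part of the cube.

\begin{definition}[Shelling]\label{def:shelling}
A \emph{shelling} of a set $R\subseteq Q_I$ is a map $v:Q_I\to\{-1\}\cup[0,1)$ that is nonnegative exactly on $R$ and satisfies the following at every $x\in R$:
\begin{equation}\label{eq:U}
\text{if $y\ne x$ and $v(y)\le v(x)$, then } s_v(x)\cap(x\sd y)\neq\emptyset. \tag{U}
\end{equation}
\end{definition}

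A shelling of all of $Q_I$ is completely unimodal. Indeed, applying \eqref{eq:U} with $y=x^i$ rules out ties between neighbors. Every face has a local minimum, and two local minima of one face would violate \eqref{eq:U}.

We use three ways of making shellings. For $j\in I$ we write $x=(x',x_j)$ with $x'\in Q_{I\setminus\{j\}}$. For $a\in\{0,1\}$ we let $J_a(x)=\{j\}$ if $x_j\ne a$, and $J_a(x)=\emptyset$ otherwise.

\begin{lemma}\label{lem:shellings}
In each part below, the function being defined equals $-1$ wherever no value is given.
\begin{enumerate}[(a)]
\item \emph{(Linear shelling.)} The function $u^{c,\cF}(x)=2^{-|I|}\,|x\sd c|$ on $R(c,\cF)$ is a shelling of $R(c,\cF)$. Its outmap there is $x\sd c$.
\item \emph{(Combing.)} Let $v_0,v_1$ be shellings of $R_0,R_1\subseteq Q_{I\setminus\{j\}}$, and let $a\in\{0,1\}$ satisfy $R_a\subseteq R_{1-a}$. Put $R=\{x\mid x'\in R_{x_j}\}$. The function
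\[
h(x)=\tfrac12\bigl(v_{x_j}(x')+|J_a(x)|\bigr)\quad\text{on }R
\]
is a shelling of $R$. Its outmap there is $s_{v_{x_j}}(x')\cup J_a(x)$.
\item \emph{(Stacking.)} Let $v$ be a shelling of $R=R(c,\cF)$. Let $w$ be a shelling of a set $S\supseteq R$ such that $s_w(x)=x\sd c$ for all $x\in R$. The function
\[
(v\stack w)(x)=\begin{cases}(1+v(x))/2 & \text{if }x\in R,\\ w(x)/2&\text{if }x\in S\setminus R\end{cases}
\]
is a shelling of $S$. Its outmap is $s_v$ on $R$ and $s_w$ on $S\setminus R$.
\end{enumerate}
\end{lemma}

By stacking, any shelling of a region $R(c,\cF)$ extends to a completely unimodal function whose edges point toward $c$ everywhere outside the region. A flexible function comes with one such shelling for every region, and these shellings agree with the function wherever they can be shown to.

\begin{definition}[Flexible function]\label{def:flexible}
A \emph{flexible function} $V$ on $Q_I$ consists of:
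\begin{itemize}
\item a shelling $v$ of $Q_I$, and a \emph{witness set} $Z_V(x)\subseteq I$ for each $x\in Q_I$;
\item for each center $c$ and upset $\cF$, a shelling $v^{c,\cF}$ of $R(c,\cF)$, and a set $K_V^{c,\cF}(x)$ for each $x\in R(c,\cF)$.
\end{itemize}
These must satisfy the following for all $c$, all $\cF$ and all $x\in R(c,\cF)$.
\begin{enumerate}[(F1)]
\item $K_V^{c,\cF}(x)\in\cF$ and $K_V^{c,\cF}(x)\subseteq x\sd c$.
\item If $\cG\subseteq\cF$ is an upset containing $K_V^{c,\cF}(x)$, then $v^{c,\cG}\ans{x}=v^{c,\cF}\ans{x}$.
\item If $\cF=2^I$, then $v^{c,\cF}=v$ and $K_V^{c,\cF}(x)=Z_V(x)\cap(x\sd c)$.
\end{enumerate}
\end{definition}

In (F2), the vertex $x$ does lie in $R(c,\cG)$, by (F1). Combining (F2) with (F3) gives the property we are after:
\begin{equation}\label{eq:keep}
Z_V(x)\cap(x\sd c)\in\cF\quad\Longrightarrow\quad x\in R(c,\cF)\ \text{ and }\ v^{c,\cF}\ans{x}=v\ans{x}.
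\end{equation}
One can think of $Z_V(x)$ as the outgoing edges of $x$ that we are able to rely on. If enough of them point toward $c$, then rebuilding the function around $c$ does not disturb $x$. The sets $K_V^{c,\cF}(x)$ play the same role for the rebuilt function, and they are what will let us rebuild it again.

The one-point cube $Q_\emptyset$ carries the \emph{trivial} flexible function, with value $0$ and all sets $Z$ and $K$ empty. The next two lemmas produce all the others that we need.

\begin{lemma}\label{lem:comb}
Let $V_0,V_1$ be flexible functions on $Q_{I\setminus\{j\}}$, and let $a\in\{0,1\}$. There is a flexible function $V=\comb_{j,a}(V_0,V_1)$ on $Q_I$ with
\begin{align*}
v(x)&=\tfrac14\bigl(2+v_{x_j}(x')+|J_a(x)|\bigr),\\
s_v(x)&=s_{v_{x_j}}(x')\cup J_a(x),\\
Z_V(x)&=Z_{V_{x_j}}(x')\cup J_a(x).
\end{align*}
\end{lemma}

\begin{proof}[Proof sketch]
All edges in direction $j$ point toward $x_j=a$. If $a=c_j$, we rebuild the two facets separately and comb them. If $a\ne c_j$, these edges point away from the new center. We then keep them only where both endpoints lie in the region, and fill in the rest of the region with the linear shelling.
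\end{proof}

Starting from trivial functions and combing each coordinate $j$ with $a=c_j$ gives a flexible function $U_c$ whose outmap and witness set at $x$ both equal $x\sd c$.

\begin{lemma}\label{lem:patch}
Let $V,W$ be flexible functions on $Q_I$, and let $R=R(c,\cF)$ be a region. Suppose that $s_w(x)=Z_W(x)=x\sd c$ for all $x\in R$. Then there is a flexible function $V_*$ with $v_*=v^{c,\cF}\stack w$ and
\[
Z_{V_*}(x)=\begin{cases}K_V^{c,\cF}(x)&\text{if }x\in R,\\ Z_W(x)&\text{if }x\notin R.\end{cases}
\]
\end{lemma}

\begin{proof}[Proof sketch]
To rebuild $V_*$ around a new center $e$, we first shrink $R$ to the vertices that remain safe when only the coordinates with $c_i=e_i$ are counted. Rebuilding $W$ around $e$ does not disturb this smaller region, so we can stack the corresponding shelling of $V$ onto it. Property (F2) for $V$ controls the effect of the shrinking.
\end{proof}

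\subsection{Composition Lower Bounds}\label{sec:composition}

Fix integers $n,b\ge 1$ and put $\beta=\sqrt{n2^{-b}}$. We will hide many instances at once, in faces of different dimensions. To avoid union bounds over them, we define hardness for any number of independent instances simultaneously.

\begin{definition}[Hard ensemble]\label{def:hard}
An \emph{ensemble} $\cD$ assigns to each $I\subseteq[n]$ a finitely supported distribution $\cD_I$ on flexible functions on $Q_I$. A \emph{batch} from $\cD$ is a finite list of independent samples $V_k\sim\cD_{I_k}$, where the sets $I_k$ are fixed in advance. Its oracle maps an address $(k,x)$ to $v_k\ans{x}$. The address is \emph{$(\delta,B)$-light} if
\[
|Z_{V_k}(x)|<\delta|I_k|-B.
\]
The ensemble is \emph{$(\delta,B,M,\alpha)$-hard} if, for every batch, every algorithm making fewer than $M$ queries outputs a $(\delta,B)$-light address with probability at most $\alpha^2$. The probability is over the batch and the measurement.
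\end{definition}

Next we choose the region on which an instance is kept. We read the coordinates in a random order and stop as soon as the vertex has agreed with the center too often.

\begin{definition}[Cut]\label{def:cut}
Fix $0<\delta\le1/4$, and let $I\subseteq[n]$ have size $d$. A \emph{cut} of $Q_I$ is a pair $(c,\pi)$, where $c\in Q_I$ and $\pi$ is an ordering of $I$. In a \emph{random cut}, the two are uniform and independent. Let $P_t$ be the set of the first $t$ coordinates in $\pi$, and define the upset
\[
\cF_\pi=\{D\subseteq I\mid |D\cap P_t|\ge\delta t-b\text{ for all }0\le t\le d\}.
\]
For $x\notin R(c,\cF_\pi)$, let $\tau\ge1$ be the first $t$ at which the inequality fails for $D=x\sd c$. The \emph{cell} of $x$ is the face of all vertices that agree with $x$ on $P_\tau$, and $\tau$ is its \emph{depth}.
\end{definition}

The cells partition the complement of $R(c,\cF_\pi)$. They can be very large: when $d>b/\delta$, the cell of $c$ has depth only $\lfloor b/\delta\rfloor+1$. Even so, a vertex with a large witness set is unlikely to be disturbed by a random cut.

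\begin{lemma}\label{lem:cut}
Fix $x\in Q_I$ and $Z\subseteq I$ with $|Z|\ge3\delta|I|$. For a random cut,
\[
\Pr[\,Z\cap(x\sd c)\notin\cF_\pi\,]\le\beta^2.
\]
\end{lemma}

Consequently, an algorithm working on a hard ensemble cannot tell whether it has been rebuilt.

\begin{lemma}\label{lem:invisible}
Let $(V_k)$ be a batch from a $(4\delta,B,M,\alpha)$-hard ensemble, with $\delta|I_k|\ge B$ for all $k$. Let $(c_k,\pi_k)$ be random cuts, independent of each other and of the batch. Call the address $(k,x)$ \emph{exposed} if $Z_{V_k}(x)\cap(x\sd c_k)\notin\cF_{\pi_k}$. Let $O$ be the oracle
\[
O(k,x)=\bigl((1+v_k(x))/2,\; s_{v_k}(x)\bigr).
\]
\begin{enumerate}[(a)]
\item An algorithm making fewer than $M$ queries to $O$ outputs an exposed address with probability at most $(\alpha+\beta)^2$.
\item Let $O_*$ be any random oracle, on the same probability space, that agrees with $O$ at all addresses that are not exposed. Let $\psi$ be the final state of an algorithm with oracle $O_*$. Let $\psi'$ be its final state when its first $m\le M$ queries are answered by $O$ instead. Then
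\[
\bigl(\E\|\psi-\psi'\|^2\bigr)^{1/2}\le2m(\alpha+\beta).
\]
\end{enumerate}
\end{lemma}

We can now place new instances in the cells. We identify a cell of depth $\tau$ with $Q_{I\setminus P_\tau}$.

\begin{lemma}\label{lem:plant}
Let $V$ be a flexible function on $Q_I$, let $(c,\pi)$ be a cut, and let $R=R(c,\cF_\pi)$. For each cell $C$, let $V_C$ be a flexible function on $C$. There is a flexible function $V_*$ on $Q_I$ with the following properties.
\begin{enumerate}[(a)]
\item If $Z_V(x)\cap(x\sd c)\in\cF_\pi$, then $v_*\ans{x}=((1+v(x))/2,\,s_v(x))$.
\item For $x\in R$, the answer $v_*\ans{x}$ is determined by $x$, the cut and $V$. For $x$ in a cell $C$, it is determined by $x$, the cut and $v_C\ans{x}$.
\item For $x\in R$, we have $|Z_{V_*}(x)|\ge\delta|I|-b$. For $x$ in a cell $C$ of depth $\tau$, we have
\[
|Z_{V_*}(x)|\ge\delta\tau-b-1+|Z_{V_C}(x)|.
\]
\end{enumerate}
\end{lemma}

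\begin{proof}[Proof sketch]
We comb the functions $V_C$ together along the decision tree that reads the coordinates in the order $\pi$, directing the edges toward $c$. We then insert $V$ on $R$ using Lemma~\ref{lem:patch}.
\end{proof}

These lemmas give the composition theorem.

\begin{proof}[Proof of Theorem~\ref{thm:composition}]
Call the two given ensembles $\cD^1$ and $\cD^2$, and put $B=B_2+b+1$. We define the new ensemble on $Q_I$ as follows. If $\delta|I|<B_1$, use the fixed function $U_0$. Otherwise, draw $V$ from $\cD^1$, a random cut, and a function $V_C$ from $\cD^2$ for each cell $C$, all independently, and apply Lemma~\ref{lem:plant}.

Consider an algorithm making $M_1+M_2-1$ queries to a batch from this ensemble. Members with $\delta|I_k|<B_1$ are known functions and have no $(\delta,B)$-light addresses, so we may discard them. For the other members, write $V_k$ for the sample from $\cD^1$, and write $O_*$ for the oracle of the batch. By Lemma~\ref{lem:plant}(a), we can apply Lemma~\ref{lem:invisible}(b) with $m=M_1$. Let $\psi$ and $\psi'$ be the two final states in that lemma.

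We first analyze the run that ends in $\psi'$. Condition on all the $V_k$ and all the cuts. The list of cells is now fixed, and the functions $V_C$ form a batch from $\cD^2$. The first $M_1$ queries do not depend on this batch. By Lemma~\ref{lem:plant}(b), each of the remaining $M_2-1$ queries can be simulated with one query to it.

Suppose the output $(k,x)$ is $(\delta,B)$-light, and put $d=|I_k|$. By Lemma~\ref{lem:plant}(c), the vertex $x$ lies in a cell $C$, say of depth $\tau$, and
\[
|Z_{V_C}(x)|<(\delta d-B)-(\delta\tau-b-1)=\delta(d-\tau)-B_2.
\]
So $(C,x)$ is a $(\delta,B_2)$-light address of the batch from $\cD^2$. This happens with probability at most $\alpha_2^2$.

Finally, let $\Pi$ project onto the $(\delta,B)$-light outputs. By Minkowski's inequality,
\begin{align*}
\bigl(\E\|\Pi\psi\|^2\bigr)^{1/2}&\le\bigl(\E\|\Pi\psi'\|^2\bigr)^{1/2}+\bigl(\E\|\psi-\psi'\|^2\bigr)^{1/2}\\
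&\le\alpha_2+2M_1(\alpha_1+\beta).\qedhere
\end{align*}
\end{proof}

\subsection{Iterating the Composition}\label{sec:iterate}

We start from an ensemble that is hard only for algorithms making no queries. Each further level multiplies the number of queries by $r$.

\begin{lemma}\label{lem:levels}
Let $r\ge1$ and $\ell\ge0$ be integers. There is a $(4^{-\ell-1},B_\ell,r^\ell,\alpha_\ell)$-hard ensemble, where
\[
B_\ell=b+\ell(r-1)(b+1)\qquad\text{and}\qquad\alpha_\ell+\beta\le2^{\ell+1}r^{\ell(\ell+1)/2}\beta.
\]
\end{lemma}

\begin{proof}
For $\ell=0$, take $U_c$ with $c$ uniform. An algorithm with no queries outputs a vertex $x$ independent of $c$, and its witness set is $x\sd c$. Apply Lemma~\ref{lem:cut} with $Z=I$ and $\delta=1/4$. Every member of $\cF_\pi$ has size at least $|I|/4-b$, so the output is light with probability at most $\beta^2$. We may take $\alpha_0=\beta$.

For $\ell\ge1$, put $\delta=4^{-\ell-1}$, and let $\cD$ be the ensemble for $\ell-1$. It is $(4\delta,B_{\ell-1},r^{\ell-1},\alpha_{\ell-1})$-hard, so it is also hard with $\delta$ in place of $4\delta$. Starting from $\cD$, apply Theorem~\ref{thm:composition} $r-1$ times. Each time, use $\cD$ as the first ensemble and the previous result as the second. This gives a $(\delta,B_\ell,r^\ell,\alpha_\ell)$-hard ensemble with
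\[
\alpha_\ell+\beta=\bigl(1+2(r-1)r^{\ell-1}\bigr)(\alpha_{\ell-1}+\beta)\le2r^\ell(\alpha_{\ell-1}+\beta).\qedhere
\]
\end{proof}

One more random cut will turn hardness for witness sets into hardness for the actual outmap. We need the following observation and a routine estimate.

\begin{lemma}\label{lem:outdegree}
If $v$ is a shelling of $R(c,\cF)$ and $x\in R(c,\cF)$, then $s_v(x)\cap(x\sd c)\in\cF$.
\end{lemma}

\begin{lemma}\label{lem:parameters}
Let $n,L,\delta,r,\epsilon$ be as in Theorem~\ref{thm:dist}, with $r\ge1$, and put $b=\lceil\log^3n\rceil$. Then
\[
B_L\le\delta n,\qquad b\le\delta n/2,\qquad 2r^L(\alpha_L+\beta)\le\epsilon.
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:dist}]
Put $b=\lceil\log^3n\rceil$. Lemma~\ref{lem:levels} gives a $(4\delta,B_L,r^L,\alpha_L)$-hard ensemble. Draw $V$ on $Q_{[n]}$ from it, and independently draw a random cut $(c,\pi)$ with parameter $\delta$. Let $R=R(c,\cF_\pi)$. The input is
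\[
f=v^{c,\cF_\pi}\stack u^{c,2^{[n]}},
\]
which is completely unimodal by Lemma~\ref{lem:shellings}. Every member of $\cF_\pi$ has size at least $\delta n-b\ge\delta n/2>0$. Hence $c\notin R$, and $c$ is the minimizer of $f$. By Lemma~\ref{lem:outdegree}, every vertex of $R$ has at least $\delta n/2$ outgoing edges.

Since $\delta n\ge B_L$, Lemma~\ref{lem:invisible} applies to the batch consisting of $V$ alone. By \eqref{eq:keep}, every vertex that is not exposed lies in $R$, and the oracle of $f$ agrees with $O$ there. Consider an algorithm with $T<r^L$ queries. Let $\psi$ be its final state on $f$, and let $\psi'$ be its final state on $O$. Then
\[
\bigl(\E\|\psi-\psi'\|^2\bigr)^{1/2}\le2T(\alpha_L+\beta)\le\epsilon.
\]

For (a), a vertex with fewer than $\delta n/2$ outgoing edges lies outside $R$, so it is exposed. Lemma~\ref{lem:invisible}(a) and Minkowski's inequality bound the probability of outputting one by
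\[
\bigl((2T+1)(\alpha_L+\beta)\bigr)^2\le\epsilon^2.
\]

For (b), the state $\psi'$ depends only on $V$, so it is independent of $c$. The outcome distributions obtained by measuring $\psi$ and $\psi'$ are within total variation distance $\|\psi-\psi'\|$, whose expectation is at most $\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For large $n$, apply Theorem~\ref{thm:dist} with $L=\lfloor(\log n)/4\rfloor$. Then $\delta n=\Theta(\sqrt n)$, so $r=n^{1/2-o(1)}$ and $r^L=n^{(1/8-o(1))\log n}$. The minimizer has no outgoing edges. By part (a), an algorithm with fewer than $r^L$ queries finds it with probability at most $\epsilon^2<2/3$. This proves the bound for $\UNI(n)$. Any algorithm for $\SINK(n)$ also solves $\UNI(n)$ by ignoring the values.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:approx}]
Apply Theorem~\ref{thm:dist}(a) with $L=\lfloor\log_4(1/(32\eta))\rfloor\ge1$. Then $\delta\ge2\eta$, so $r\ge n^{1/2-o(1)}$, and $L=\Omega(\log(1/\eta))$.
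\end{proof}

\section{Conclusion and Future Work}

The black-box abstraction of strategy improvement, like that of value iteration, admits no polynomial-query algorithm, classical or quantum. We have not determined its query complexity. A large gap remains between $n^{\Omega(\log n)}$ and the $e^{O(\sqrt n)}$ upper bound. Our method stops at a quasi-polynomial bound because of the factor $4$ in Theorem~\ref{thm:composition}. Only about half of the outgoing edges of a vertex point toward a random center, so this construction must lose a constant factor. It would be interesting to know whether another construction avoids that loss, or whether it reflects a quasi-polynomial algorithm.

Our instances are abstract, and we do not claim that they arise from games or linear programs. The lower bound says that a polynomial algorithm for such a class must use more than the unique sink property and acyclicity. Identifying which further properties suffice is a natural next step.

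\appendix

\section{Flexible Function Deferred Proofs}\label{app:flexible}

\begin{proof}[Proof of Lemma~\ref{lem:shellings}]
In each part, the stated values lie in $[0,1)$. It remains to compute the outmap and check \eqref{eq:U}.

\emph{(a)} Write $u=u^{c,\cF}$, and let $x\in R(c,\cF)$. Flipping a coordinate in $x\sd c$ either leaves the region or reduces the distance to $c$, so it lowers $u$. Flipping any other coordinate stays in the region and raises $u$. Hence $s_u(x)=x\sd c$. If $y\ne x$ and $x\sd y$ is disjoint from $x\sd c$, then $y\sd c$ strictly contains $x\sd c$. In that case $y$ is in the region and $u(y)>u(x)$. This proves \eqref{eq:U}.

\emph{(b)} Within the facet $x_j=p$, the function $h$ orders the vertices exactly as $v_p$ does. This determines the outmap in the directions other than $j$. It also gives \eqref{eq:U} whenever $y_j=x_j$. Now let $x\in R$ and $y_j\ne x_j$.

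If $x_j\ne a$, then $h(x)\ge1/2>h(x^j)$. So $j\in s_h(x)$, and $j\in x\sd y$.

If $x_j=a$, then $x'\in R_a\subseteq R_{1-a}$. So $h(x^j)\ge1/2>h(x)$, and $j\notin s_h(x)$. Suppose $h(y)\le h(x)$. Then $y\notin R$, so $y'\notin R_{1-a}$ and therefore $y'\notin R_a$. Thus $y'\ne x'$ and $v_a(y')=-1<v_a(x')$. By \eqref{eq:U} for $v_a$, the set $s_{v_a}(x')$ meets $x'\sd y'$.

\emph{(c)} Write $h=v\stack w$. First let $x\in R$. Every vertex $y$ compares with $x$ in the same way under $h$ as under $v$, since the vertices outside $R$ are strictly lower in both. So $s_h(x)=s_v(x)$, and \eqref{eq:U} carries over.

Now let $x\in S\setminus R$. Every $y\notin R$ compares with $x$ in the same way under $h$ as under $w$. Every $y\in R$ has $h(y)>h(x)$. Suppose that $x^i\in R$. Moving away from $c$ cannot leave $R$, so $i\in x^i\sd c=s_w(x^i)$, which means $w(x^i)>w(x)$. Such a coordinate $i$ is therefore in neither $s_h(x)$ nor $s_w(x)$. It follows that $s_h(x)=s_w(x)$. Finally, if $h(y)\le h(x)$, then $y\notin R$ and $w(y)\le w(x)$. So \eqref{eq:U} follows from \eqref{eq:U} for $w$.
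\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:comb}]
Fix a center $c$ and an upset $\cF$ on $I$. For $p\in\{0,1\}$, put $T_p=\{j\}$ if $a=c_j\ne p$, and $T_p=\emptyset$ otherwise. For every $x$ we then have
\begin{equation}\label{eq:T}
T_{x_j}=J_a(x)\cap(x\sd c).
\end{equation}
Define upsets on $I\setminus\{j\}$ by
\[
\cE_p=\{D\subseteq I\setminus\{j\}\mid D\cup T_p\in\cF\}.
\]
Since $T_a=\emptyset$, we have $\cE_a\subseteq\cE_{1-a}$. So we may comb $v_0^{c',\cE_0}$ and $v_1^{c',\cE_1}$ by Lemma~\ref{lem:shellings}(b). This gives a shelling $h$ of
\[
E=\{x\mid x'\sd c'\in\cE_{x_j}\}.
\]
If $a=c_j$, then $E=R(c,\cF)$. If $a\ne c_j$, then $E$ is the region of $c$ and the upset $\{D\subseteq I\mid D\setminus\{j\}\in\cF\}$. In both cases $E$ is a region with center $c$ contained in $R(c,\cF)$. By parts (a) and (c) of Lemma~\ref{lem:shellings}, we can define
\[
v^{c,\cF}=h\stack u^{c,\cF},\qquad
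K_V^{c,\cF}(x)=\begin{cases}K_{V_{x_j}}^{c',\cE_{x_j}}(x')\cup T_{x_j}&\text{if }x\in E,\\ x\sd c&\text{if }x\in R(c,\cF)\setminus E.\end{cases}
\]

\emph{(F1).} For $x\in E$, this follows from (F1) for $V_{x_j}$, the definition of $\cE_{x_j}$, and \eqref{eq:T}. For $x\notin E$ it is immediate.

\emph{(F2).} Let $\cG\subseteq\cF$ be an upset containing $K_V^{c,\cF}(x)$. Let $\tilde\cE_p\subseteq\cE_p$ and $\tilde E\subseteq E$ be the objects built from $\cG$ in place of $\cF$.
\begin{itemize}
\item Suppose $x\in E$. Then $K_{V_{x_j}}^{c',\cE_{x_j}}(x')\in\tilde\cE_{x_j}$. Hence $x\in\tilde E$, and (F2) for $V_{x_j}$ gives
\[
v_{x_j}^{c',\tilde\cE_{x_j}}\ans{x'}=v_{x_j}^{c',\cE_{x_j}}\ans{x'}.
\]
Both $v^{c,\cG}\ans{x}$ and $v^{c,\cF}\ans{x}$ are obtained from this answer by the same formulas.
\item Suppose $x\notin E$. Then $x\sd c\in\cG$, so $x\in R(c,\cG)\setminus\tilde E$. Both answers equal $(2^{-|I|-1}|x\sd c|,\;x\sd c)$.
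\end{itemize}

\emph{(F3).} If $\cF=2^I$, then $E=Q_I$ and $v_p^{c',\cE_p}=v_p$. So $v^{c,\cF}=(1+h)/2$ is the function $v$ in the statement, for every $c$, and it has the stated outmap. By (F3) for $V_{x_j}$ and \eqref{eq:T},
\[
K_V^{c,\cF}(x)=\bigl(Z_{V_{x_j}}(x')\cup J_a(x)\bigr)\cap(x\sd c)=Z_V(x)\cap(x\sd c).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:patch}]
Fix a center $e$, and let $A=\{i\in I\mid c_i=e_i\}$. For every $x$,
\begin{equation}\label{eq:A}
D\subseteq x\sd c\quad\Longrightarrow\quad D\cap(x\sd e)=D\cap A.
\end{equation}
For an upset $\cG$, define
\[
\cF[\cG]=\{D\in\cF\mid D\cap A\in\cG\},\qquad R[\cG]=R(c,\cF[\cG])\subseteq R.
\]
The family $\cF[\cG]$ is an upset, and it shrinks when $\cG$ does.

Let $x\in R[\cG]$. By the hypothesis on $W$ and \eqref{eq:A},
\[
Z_W(x)\cap(x\sd e)=(x\sd c)\cap A\in\cG.
\]
By \eqref{eq:keep} for $W$, it follows that $x\in R(e,\cG)$ and that the outmap of $w^{e,\cG}$ at $x$ is $s_w(x)=x\sd c$. So Lemma~\ref{lem:shellings}(c) applies, and we can define a shelling of $R(e,\cG)$ by
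\[
v_*^{e,\cG}=v^{c,\cF[\cG]}\stack w^{e,\cG}.
\]
We also set
\[
K_{V_*}^{e,\cG}(x)=\begin{cases}K_V^{c,\cF[\cG]}(x)\cap A&\text{if }x\in R[\cG],\\ K_W^{e,\cG}(x)&\text{if }x\in R(e,\cG)\setminus R[\cG].\end{cases}
\]

\emph{(F1).} For $x\in R[\cG]$, the set $K_V^{c,\cF[\cG]}(x)$ belongs to $\cF[\cG]$ and is contained in $x\sd c$. Its intersection with $A$ therefore belongs to $\cG$, and by \eqref{eq:A} it is contained in $x\sd e$. For the other vertices, use (F1) for $W$.

\emph{(F2).} Let $\cH\subseteq\cG$ be an upset containing $K_{V_*}^{e,\cG}(x)$.
\begin{itemize}
\item Suppose $x\in R[\cG]$. The set $K_V^{c,\cF[\cG]}(x)$ belongs to $\cF$, and its intersection with $A$ belongs to $\cH$. So it belongs to $\cF[\cH]$. Hence $x\in R[\cH]$, and (F2) for $V$ gives $v^{c,\cF[\cH]}\ans{x}=v^{c,\cF[\cG]}\ans{x}$.
\item Suppose $x\notin R[\cG]$. Then $x\in R(e,\cH)\setminus R[\cH]$, and (F2) for $W$ gives $w^{e,\cH}\ans{x}=w^{e,\cG}\ans{x}$.
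\end{itemize}
In each case $x$ is in the same layer of both stacks, and that layer gives the same answer. Thus $v_*^{e,\cH}\ans{x}=v_*^{e,\cG}\ans{x}$.

\emph{(F3).} If $\cG=2^I$, then $\cF[\cG]=\cF$ and $w^{e,\cG}=w$. So $v_*^{e,\cG}=v^{c,\cF}\stack w$ for every $e$. For $x\in R$, \eqref{eq:A} gives
\[
K_{V_*}^{e,\cG}(x)=K_V^{c,\cF}(x)\cap A=Z_{V_*}(x)\cap(x\sd e).
\]
For $x\notin R$, the required identity is (F3) for $W$.
\end{proof}

\section{Composition Lower Bound Deferred Proofs}\label{app:composition}

\begin{proof}[Proof of Lemma~\ref{lem:cut}]
Let $d=|I|$. The condition for $t=0$ always holds, so fix $1\le t\le d$ and let $X=|Z\cap(x\sd c)\cap P_t|$. Each coordinate lies in $x\sd c$ independently with probability $1/2$. Hence
\[
\E[2^{-X}\mid\pi]=(3/4)^{|Z\cap P_t|}=\prod_{i\in P_t}a_i,
\]
where $a_i=3/4$ for $i\in Z$ and $a_i=1$ otherwise. The set $P_t$ is a uniformly random $t$-subset of $I$. By Maclaurin's inequality, the average product of $t$ of the $a_i$ is at most the $t$th power of their mean. Therefore
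\[
\E[2^{-X}]\le\Bigl(1-\frac{|Z|}{4d}\Bigr)^t\le e^{-3\delta t/4}\le2^{-\delta t},
\]
where the last step uses $3/4>\ln2$. Markov's inequality gives $\Pr[X<\delta t-b]\le2^{-b}$. A union bound over $t$ gives $d\,2^{-b}\le\beta^2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:invisible}]
\emph{(a)} The oracle $O$ is the oracle of the batch up to a known rescaling. So the output is $(4\delta,B)$-light with probability at most $\alpha^2$. The batch and the output are jointly independent of the cuts. Condition on a batch and an output $(k,x)$ that is not light. Then
\[
|Z_{V_k}(x)|\ge4\delta|I_k|-B\ge3\delta|I_k|,
\]
so by Lemma~\ref{lem:cut} the output is exposed with probability at most $\beta^2$. The total probability is at most $\alpha^2+\beta^2\le(\alpha+\beta)^2$.

\emph{(b)} Apply Lemma~\ref{lem:hybrid}, taking the run that ends in $\psi'$ as the first run. For $t>m$ both runs use $O_*$, so $p_t=0$. For $t\le m$, the state before query $t$ was prepared with $t-1<M$ queries to $O$. Measuring its address register is an algorithm covered by part (a), and the two oracles differ only at exposed addresses. Thus $\E[p_t]\le(\alpha+\beta)^2$. By Minkowski's inequality,
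\[
\bigl(\E\|\psi-\psi'\|^2\bigr)^{1/2}\le2\sum_{t=1}^m\E[p_t]^{1/2}\le2m(\alpha+\beta).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:plant}]
Consider the decision tree that reads the coordinates of $x$ in the order $\pi$. It stops at the first $t$ with $|(x\sd c)\cap P_t|<\delta t-b$, or when all coordinates have been read. Its leaves are the cells and the single vertices of $R$. Give each cell $C$ the function $V_C$, and give each vertex of $R$ the trivial function. Working from the leaves to the root, apply $\comb_{j,c_j}$ at each node that reads coordinate $j$. Let $W$ be the flexible function obtained at the root.

By Lemma~\ref{lem:comb}, every $x\in R$ has $s_w(x)=Z_W(x)=x\sd c$. For $x$ in a cell $C$ of depth $\tau$, the same lemma gives the disjoint unions
\begin{align*}
s_w(x)&=\bigl((x\sd c)\cap P_\tau\bigr)\cup s_{v_C}(x),\\
Z_W(x)&=\bigl((x\sd c)\cap P_\tau\bigr)\cup Z_{V_C}(x).
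\end{align*}
It also shows that $w(x)$ is an affine function of $v_C(x)$ whose coefficients depend only on $x$ and the cut. Let $V_*$ be the result of applying Lemma~\ref{lem:patch} to $V$, $W$ and $R$. Then $v_*=v^{c,\cF_\pi}\stack w$.

Part (a) follows from \eqref{eq:keep} and Lemma~\ref{lem:shellings}(c). For part (b), the answer on $R$ is a rescaled answer of $v^{c,\cF_\pi}$. The answer on a cell is a rescaled answer of $w$, which was described above.

For part (c), a vertex $x\in R$ has $Z_{V_*}(x)=K_V^{c,\cF_\pi}(x)\in\cF_\pi$, and this set has size at least $\delta|I|-b$. A vertex $x$ in a cell of depth $\tau$ has $Z_{V_*}(x)=Z_W(x)$. The tree did not stop at time $\tau-1$, so
\[
|(x\sd c)\cap P_\tau|\ge\delta(\tau-1)-b\ge\delta\tau-b-1.\qedhere
\]
\end{proof}

\section{Iteration Deferred Proofs}\label{app:iterate}

\begin{proof}[Proof of Lemma~\ref{lem:outdegree}]
Let $D=s_v(x)\cap(x\sd c)$, and let $y$ be the vertex with $y\sd c=D$. Suppose $D\notin\cF$. Then $y\notin R(c,\cF)$, so $y\ne x$ and $v(y)=-1<v(x)$. But $x\sd y=(x\sd c)\setminus D$ is disjoint from $s_v(x)$. This contradicts \eqref{eq:U}.
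\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:parameters}]
Write $\lambda=\log n$. Since $r\ge1$, we have $\delta n\ge\lambda^4\ge1$. Hence $4^{L+2}\le n$, which gives $L\le\lambda/2-2$ and $\lambda\ge6$. It follows that
\[
L(b+1)\le\tfrac{\lambda}{2}(\lambda^3+2)\le\lambda^4\qquad\text{and}\qquad2b\le2\lambda^3+2\le\lambda^4\le\delta n.
\]
The second chain is the second claim. The first chain gives the first claim:
\[
B_L=b+L(r-1)(b+1)\le rL(b+1)\le r\lambda^4\le\delta n.
\]
For the third claim, note that $2^{L+2}\le\sqrt n$, that $r\le n$, and that $L(L+3)/2\le\lambda^2/8$. By Lemma~\ref{lem:levels},
\[
2r^L(\alpha_L+\beta)\le2^{L+2}\,r^{L(L+3)/2}\sqrt{n2^{-b}}\le2^{\lambda+\lambda^3/8-\lambda^3/2}\le2^{-\lambda^3/4}=\epsilon.\qedhere
\]
\end{proof}

\end{document}
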